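\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\wb}{\mathbf{w}}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\title{Toric degenerations of flag varieties of all Lie types\\ from Coxeter tableaux}
\author{Claude}
\date{Autonomous unpublished manuscript}

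\begin{document}
\maketitle

\begin{abstract}
We attach a family of tableaux to each numbering of the Dynkin diagram of a semisimple group, and prove that every tableau has a unique sorted form. We deduce that the Pl\"ucker ideal of every flag variety, in every Lie type and every characteristic, has a toric initial ideal with a quadratic Gr\"obner basis. The special fibre is a Gorenstein toric Fano variety. Its polytopes are lattice polytopes which depend additively on the highest weight, as the Gelfand-Cetlin polytopes do in type $A$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A toric degeneration is most useful when it can be seen in the given equations of a variety, that is, when the defining ideal has a prime binomial initial ideal. For the flag variety of $\mathrm{SL}_n$ the model is the Gelfand-Cetlin degeneration \cite{GL96,KM05}. The Pl\"ucker forms are a SAGBI basis, the toric relations are quadratic moves on tableaux, and the polytope of any highest weight is a Minkowski sum of polytopes of fundamental weights. Clarke and Mohammadi \cite{CM} found further quadratically generated toric initial ideals for $\mathrm{SL}_n$, replacing semi-standard tableaux by matching field tableaux.

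\smallskip

For a general semisimple group, even the existence of one toric initial ideal of the Pl\"ucker ideal is a problem. String parametrizations give toric degenerations in all types \cite{Cal02,AB04}, but these may need generators of higher degree and their polytopes may fail to be integral, already in type $A$ \cite{BLMM,Ste19}. Standard monomial theory uses only the Pl\"ucker forms, but its special fibres are in general reducible \cite{Lit98,Chi00}. Degenerations with neither defect have been found type by type: for minuscule varieties in \cite{GL96}, in types $A$, $C$ and $G_2$ in \cite{FFL17}, and in the classical types and $G_2$ by Fujita \cite{Fuj18}. For the corresponding tropical varieties see \cite{BLMM,BF23} and the recent computations for $G_2$ and the Cayley plane \cite{JKSV,Cor26}. To our knowledge, no toric initial ideal has been given for the full flag varieties of types $F_4$, $E_6$, $E_7$ and $E_8$. Nor are we aware of a degeneration of these varieties to a Gorenstein toric Fano variety, as asked for in \cite{Ste20}.

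\smallskip

Here we solve the problem for all types by a single construction. A numbering of the Dynkin diagram determines a Coxeter element, and a rule for adding boxes which generalizes the one for Young diagrams. This rule produces a set $Z(\lambda)$ of integer vectors for each dominant weight $\lambda$. We call these vectors columns, and sequences of them \emph{Coxeter tableaux}. Let $J$ be the binomial ideal which identifies tableaux with the same shape and the same sum of columns. Our main result, Theorem~\ref{thm:main}, is the following.
\begin{quote}
\emph{For every flag variety of every semisimple group, in any characteristic, the toric ideal $J$ is an initial ideal of the Pl\"ucker ideal. It has a quadratic Gr\"obner basis and defines a normal toric variety.}
\end{quote}
The same holds for the embedding given by any ample line bundle. It follows that the convex hulls of the sets $Z(\lambda)$ are additive in $\lambda$, and that every flag variety degenerates to a Gorenstein toric Fano variety. The theorem also holds for a family of Schubert varieties which exhausts the flag variety of any symmetrizable Kac-Moody group.

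\smallskip

The proof joins two lines of earlier work. The sets $Z(\lambda)$ turn out to be the polyhedral realizations of crystals \cite{NZ97,Nas99} for a periodic word. Fujita and Naito \cite{FN17} identified these realizations with sets of initial monomials, and they also underlie \cite{Fuj18}. On the other hand, for simply-laced groups $Z(\lambda)$ indexes certain graded quiver varieties of Nakajima \cite{Nak01,Nak03}. In that case the identity $Z(\lambda+\mu)=Z(\lambda)+Z(\mu)$ is a translation of the results on maximally singular product monomial crystals of Kamnitzer, Tingley, Webster, Weekes and Yacobi \cite[\S2.5]{KTWWY}, completed in \cite{KLLPW}. Its consequence for toric degenerations seems not to have been observed. We prove the stronger statement that each tableau has a \emph{unique} sorted form, which is recognized on pairs of columns. Uniqueness carries the result over to the non-simply-laced types, and the pairwise criterion gives the quadratic Gr\"obner basis.

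\smallskip

In \S\ref{sec:prelim} we define Coxeter tableaux and their ideals, and recall what we need about crystals. In \S\ref{sec:ideals} we prove the sorting theorem and construct the Gr\"obner basis. In \S\ref{sec:algebras} we show that the Pl\"ucker forms are a SAGBI basis, and draw the consequences for polytopes and Schubert varieties.

\section{Preliminaries}\label{sec:prelim}

Let $\KK$ be an algebraically closed field of any characteristic. Let $G$ be a simply connected semisimple group over $\KK$ with a Borel subgroup $B$. We number the simple roots by $[r]=\{1,\dots,r\}$ in an arbitrary way. The Cartan matrix has entries $c_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$, and we fix positive integers $d_i$ with $d_ic_{ij}=d_jc_{ji}$. Dominant weights are written $\lambda=\sum_i\lambda_i\omega_i$.

\medskip

\noindent{\bf 2.1. Flag varieties.}
Let $V(\lambda)$ be the Weyl module with highest weight vector $v_\lambda$. Let $R_\lambda=H^0(G/B,\Lc_\lambda)$ be the space of regular functions $f$ on $G$ with $f(gb)=\lambda(b)f(g)$ for $b\in B$. Sending $\xi$ to the function $g\mapsto \xi(gv_\lambda)$ identifies $V(\lambda)^*$ with $R_\lambda$, see \cite[II.2]{Jan03}.

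Fix nonzero dominant weights $\mu^1,\dots,\mu^q$. They determine a parabolic subgroup $Q$, an embedding, and a graded algebra:
\[
G/Q\subset \mathbb{P}(V(\mu^1))\times\dots\times\mathbb{P}(V(\mu^q)),\qquad
\Ac=\bigoplus_{m\in\mathbb{N}^q}R_{m\cdot\mu},\quad\text{where } m\cdot\mu=\sum_a m_a\mu^a .
\]
Bases of $R_{\mu^1},\dots,R_{\mu^q}$ are specified in Theorem~\ref{thm:basis}. We call their elements the \emph{Pl\"ucker forms}, and the ideal $I$ of relations among them the \emph{Pl\"ucker ideal}. The main case is the one where the $\mu^a$ are distinct fundamental weights. For $G=\mathrm{SL}_n$, the Pl\"ucker forms are then the usual minors, up to sign.

\medskip

\noindent{\bf 2.2. Gr\"obner degenerations and SAGBI bases.}
For a weight vector $\wb$, we write $\init_\wb(F)$ for the sum of the terms of \emph{largest} weight of a polynomial $F$. The ideal $\init_\wb(I)=\langle \init_\wb(F):F\in I\rangle$ defines a flat degeneration of the variety of $I$. A subset of a subalgebra of a polynomial ring is a \emph{SAGBI basis}, for a given monomial order, if the initial monomial of every nonzero element of the subalgebra is a product of initial monomials of elements of the subset.

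\medskip

\noindent{\bf 2.3. Coxeter tableaux.}
For $k\in\ZZ$, let $i_k\in[r]$ be the residue of $k$ modulo $r$. Thus $i_1,i_2,\dots$ is the periodic word $1,\dots,r,1,\dots,r,\dots$. Let $\ZZ^\infty$ be the group of finitely supported integer sequences $x=(x_k)_{k\geq1}$, with standard basis $e_k$. We write $|x|=\sum_kx_k$, and $x\le y$ if $x_k\le y_k$ for all $k$. With the conventions $x_k=0$ for $k\le 0$ and $\lambda_k=0$ for $k>r$, we put
\begin{equation}\label{eq:u}
u_k(\lambda,x)=\lambda_k-x_k-x_{k-r}-\sum_{k-r<l<k}c_{i_ki_l}\,x_l\qquad(k\geq1).
\end{equation}
Note that $u_k$ is linear in the pair $(\lambda,x)$.

\begin{definition}\label{def:tableau}
Let $Z(\lambda)$ be the smallest subset of $\ZZ^\infty$ which contains $0$ and satisfies
\[
x\in Z(\lambda)\ \text{ and }\ u_k(\lambda,x)>0\quad\Longrightarrow\quad x+e_k\in Z(\lambda).
\]
Its elements are the \emph{columns of shape $\lambda$}, and we regard the shape as part of a column. For a column $x$, and a column $y$ of shape $\mu$, we put
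\[
\delta(x,y)=\sum_{k\geq1}d_{i_k}\,x_k\,u_k(\mu,y).
\]
A \emph{Coxeter tableau} of shape $(\lambda^1,\dots,\lambda^n)$ is a sequence $(x^1,\dots,x^n)$ with $x^a\in Z(\lambda^a)$. Its \emph{content} is $x^1+\dots+x^n$. It is \emph{sorted} if $\delta(x^a,x^b)=0$ for all $a<b$.
\end{definition}

Let $S=\KK[P_{a,x}: a\in[q],\ x\in Z(\mu^a)]$. The \emph{Coxeter tableau ideal} $J$ is the kernel of the monomial map
\begin{equation}\label{eq:monomial}
S\longrightarrow\KK[z_1,\dots,z_q,t_1,t_2,\dots],\qquad P_{a,x}\longmapsto z_a\,t^x .
\end{equation}

\begin{example}\label{ex:A}
Let $G=\mathrm{SL}_n$ with the usual numbering, and let $\lambda=\omega_j$. Identify the box in row $m$ and column $m'$ of a $j\times(n-j)$ rectangle with the $m$th occurrence of the letter $j-m+m'$ in the periodic word. Then Definition~\ref{def:tableau} is the usual rule for adding a box, and the columns are the Young diagrams in the rectangle. Record a diagram with row lengths $\ell_1\ge\dots\ge\ell_j$ as the $j\times1$ array with entry $\ell_m+j-m+1$ in row $m$. Two tableaux of the same shape have the same content exactly when their arrays are row-wise equal. So, after reversing the order of $[n]$, the ideal $J$ is the ideal of the diagonal matching field in \cite{CM}.
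\end{example}

\begin{example}\label{ex:G2}
Let $G$ be of type $G_2$ with $c_{12}=-3$, $c_{21}=-1$ and $(d_1,d_2)=(1,3)$. Omitting final zeros, the columns of shape $\omega_1$ are
\[
0,\quad 1,\quad 11,\quad 111,\quad 112,\quad 1121,\quad 11211 .
\]
We have $\delta(111,111)=1$ and $\delta(11,112)=0$. So the tableau $(111,111)$ is not sorted, and $(11,112)$ is a sorted tableau with the same content. Here $G/Q$ is the five-dimensional quadric and $J=\langle P_{111}^2-P_{11}P_{112}\rangle$.
\end{example}

\noindent{\bf 2.4. Crystals.}
We recall the crystal operators of \cite{NZ97,Nas99}. Fix $\lambda$ and $x\in\ZZ^\infty$, and put
\[
\sigma_k=x_k+\sum_{l>k}c_{i_ki_l}x_l\quad(k\geq1),\qquad
\sigma_{i-r}=-\lambda_i+\sum_{l\geq1}c_{ii_l}x_l\quad(i\in[r]).
\]
Comparing with \eqref{eq:u}, we find that
\begin{equation}\label{eq:sigma}
u_k(\lambda,x)=\sigma_k-\sigma_{k-r}\qquad(k\geq1).
\end{equation}
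Let $K_i$ be the set of indices at which the sequence $\sigma_{i-r},\sigma_i,\sigma_{i+r},\dots$ attains its maximum. If $k=\min K_i$ is positive, put $\tilde f_ix=x+e_k$. If $K_i$ is finite and $k=\max K_i$ is positive, put $\tilde e_ix=x-e_k$. Otherwise the operators are undefined. Subtracting $e_k$ lowers $\sigma_k$ by one, lowers the earlier terms of the sequence by two, and fixes the later ones. Hence $\tilde f_i\tilde e_ix=x$ whenever $\tilde e_ix$ is defined. Let $\Bc(\lambda)$ be the set of vectors obtained from $0$ by applying the operators $\tilde f_i$ repeatedly.

Let $\gamma_i(t)=\exp(tf_i)$ be the root subgroup of $-\alpha_i$. For $L\geq1$, put
\[
\gamma(t_1,\dots,t_L)=\gamma_{i_L}(t_L)\cdots\gamma_{i_2}(t_2)\,\gamma_{i_1}(t_1).
\]
Monomials are ordered lexicographically, with $z_1>\dots>z_q>t_1>t_2>\cdots$.

\begin{theorem}[\cite{Kas93a,Kas93b,Nas99,FN17}]\label{thm:basis}
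The space $R_\lambda$ has a basis $\{p_x:x\in\Bc(\lambda)\}$ such that the polynomial $p_x(\gamma(t_1,\dots,t_L))$ has initial term $t^x$, with coefficient one, whenever $x$ is supported in $[L]$.
\end{theorem}

Since \cite{FN17} is written for reduced words and over $\CC$, we recall why neither restriction matters. The basis is the dual canonical basis, which is a $\ZZ$-basis of the dual of the integral Weyl module. Its elements restrict to dual canonical basis elements $p_b$ on the negative unipotent subgroup, indexed by the $b\in B(\infty)$ with $\varepsilon_i^*(b)\le\lambda_i$ for all $i$. The highest term in $t$ of $p_b(g\gamma_i(t))$ is $t^mp_{b'}(g)$, where $m=\varepsilon_i^*(b)$ and $b'=(\tilde e_i^*)^mb$, see \cite[\S5]{Kas93a} and \cite[\S2]{Kas93b}. Iterating along the periodic word gives the initial term $t^x$, where $x$ is the image of $b$ under the Kashiwara embedding. By \cite{Nas99}, these images form $\Bc(\lambda)$. All these facts are proved for symmetrizable Kac-Moody algebras. So over $\CC$ the theorem also holds for their groups, with $R_\lambda$ the restricted dual of $V(\lambda)$.

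\section{Coxeter tableau ideals}\label{sec:ideals}

In this section we prove that every tableau can be sorted in exactly one way, and deduce that $J$ has a quadratic Gr\"obner basis. The idea is that the tableaux of a given shape and content index the strata of an irreducible variety, and the sorted tableau indexes the dense stratum. In \S3.1 and \S3.2, the matrix $(c_{ij})$ may be any symmetrizable generalized Cartan matrix. The auxiliary vector spaces and varieties are complex, independently of $\KK$.

\medskip

\noindent{\bf 3.1. Symmetric Cartan matrices.}
Assume that all $d_i$ are equal to one. Take the graph on $[r]$ with $-c_{ij}$ edges between $i$ and $j$ for $i\ne j$. Each edge gives two opposite arrows $h$ and $\bar h$. For $k\in\ZZ$, let $H_k$ be the set of arrows starting at $i_k$. For $h\in H_k$, let $hk$ be the integer $l$ with $k-r<l<k$ such that $h$ ends at $i_l$. Then $\bar h(hk)=k-r$.

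Let $W=\bigoplus_kW_k$ be a graded vector space with $\dim W_k=\lambda_k$, so that $W_k=0$ for $k>r$. Let $M=\bigoplus_{k\geq1}M_k$ be a finite-dimensional graded vector space. We consider a graded map $\phi\colon M\to W$ and operators $A_h$ on $M$, where $A_h$ maps $M_k$ to $M_{hk}$ if $h\in H_k$, and to zero otherwise. A \emph{submodule} is a graded subspace preserved by all $A_h$.

\begin{definition}
The data $(M,A,\phi)$ form a \emph{$\lambda$-module} if
\begin{equation}\label{eq:relation}
\sum_hA_{\bar h}A_h=0
\end{equation}
and they are \emph{stable}, meaning that $\ker\phi$ contains no nonzero submodule. We write $D(\lambda)\subset\ZZ^\infty$ for the set of dimension vectors of $\lambda$-modules.
\end{definition}

For $k\geq1$, consider the maps
\[
M_k\xrightarrow{\ \iota_k\ }E_k:=W_k\oplus\bigoplus_{h\in H_k}M_{hk}\xrightarrow{\ \beta_k\ }M_{k-r},
\qquad \iota_k=(\phi,(A_h)),\quad \beta_k=(0,(A_{\bar h})).
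\]
The relation \eqref{eq:relation} says that $\beta_k\iota_k=0$ for all $k$. The lowest graded piece of a submodule is killed by all $A_h$, so stability says that every $\iota_k$ is injective. If $M$ has dimension vector $x$, then
\begin{equation}\label{eq:euler}
u_k(\lambda,x)=\dim E_k-\dim M_k-\dim M_{k-r}.
\end{equation}

\begin{lemma}\label{lem:boxes}
Let $x\in D(\lambda)$ and $k\geq1$.
\begin{itemize}
\item[(a)] If $u_k(\lambda,x)>0$, then $x+e_k\in D(\lambda)$.
\item[(b)] If $u_{k+r}(\lambda,x)<0$, then $x-e_k\in D(\lambda)$.
\item[(c)] If $k\le r$, then $u_k(\lambda,x)\geq0$.
\item[(d)] If $y\in D(\mu)$, then $x+y\in D(\lambda+\mu)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M$ be a $\lambda$-module of dimension vector $x$.

(a) By \eqref{eq:euler}, the kernel of $\beta_k$ is larger than $\iota_k(M_k)$. Replace $M_k$ by a subspace of $\ker\beta_k$ which contains $\iota_k(M_k)$ as a hyperplane, and let its inclusion in $E_k$ define the maps leaving it. The relation and the injectivity of $\iota$ hold in degree $k$ by construction. In all other degrees they are inherited from $M$.

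(b) The rank of $\beta_{k+r}$ is at most $\dim E_{k+r}-\dim M_{k+r}$, which is less than $\dim M_k$. The image of $\beta_{k+r}$ is the sum of the images of all the $A_h$ in $M_k$. Replacing $M_k$ by a hyperplane which contains this image gives a submodule of $M$, and a submodule is again a $\lambda$-module.

Part (c) holds because $\iota_k$ is injective and $M_{k-r}=0$. For (d), take a direct sum.
\end{proof}

Let $(M,A,\phi)$ be a $\lambda$-module and $(M',A',\phi')$ a $\mu$-module, with dimension vectors $x$ and $y$. We define $\delta(x,y)$ by the formula in Definition~\ref{def:tableau}. Consider the sequence $C(M,M')$ given by
\[
\bigoplus_k\Hom(M_k,M'_k)\xrightarrow{\ \partial_0\ }\bigoplus_k\Hom(M_k,E'_k)\xrightarrow{\ \partial_1\ }\bigoplus_k\Hom(M_k,M'_{k-r}),
\]
\[
\partial_0(g)=\big(\phi'g,\,(A'_hg-gA_h)_h\big),\qquad
\partial_1\big(\psi,(Y_h)_h\big)=\sum_h\big(A'_{\bar h}Y_h+Y_{\bar h}A_h\big).
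\]
Here $\psi\colon M\to W'$ is graded, and $Y_h$ maps $M_k$ to $M'_{hk}$ for $h\in H_k$. By \eqref{eq:relation}, we have $\partial_1\partial_0=0$.

\begin{lemma}\label{lem:complex}
The map $\partial_0$ is injective and $\partial_1$ is surjective. The middle cohomology of $C(M,M')$ has dimension $\delta(x,y)$. In particular $\delta(x,y)\geq0$.
\end{lemma}

\begin{proof}
If $\partial_0(g)=0$, then $g(M)$ is a submodule of $M'$ inside $\ker\phi'$, so $g=0$.

The trace pairing identifies the dual of the last term with the space of maps $\eta\colon M'\to M$ which raise degrees by $r$. Suppose that $\eta$ annihilates the image of $\partial_1$. Then
\[
\sum_h\tr\big((\eta A'_{\bar h}+A_{\bar h}\eta)\,Y_h\big)=0\quad\text{for all }(Y_h).
\]
The components of $\eta A'_{\bar h}+A_{\bar h}\eta$ are maps $M'_{hk}\to M_k$, and those of $Y_h$ are arbitrary maps $M_k\to M'_{hk}$. Hence $A_{\bar h}\eta=-\eta A'_{\bar h}$ for all $h$, and $\eta(M')$ is a submodule of $M$. It lies in degrees greater than $r$, where $\phi$ vanishes. So $\eta=0$ by stability. The dimension of the cohomology now follows from \eqref{eq:euler}.
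\end{proof}

Fix $M$ of dimension vector $x\in D(\lambda)$, and let $\GL(M)=\prod_k\GL(M_k)$. The space $E_k$ involves only the pieces of $M$ of degree less than $k$. So the stable pairs $(A,\phi)$ form a principal $\GL(M)$-bundle over the tower of Grassmann bundles obtained by choosing subspaces $M_1\subset E_1$, $M_2\subset E_2,\dots$ in turn. The relation \eqref{eq:relation} cuts out a projective variety $X(\lambda,x)$ in this tower. Its points are the isomorphism classes of $\lambda$-modules of dimension vector $x$, and it carries tautological bundles $\mathcal{M}_k$.

These are graded quiver varieties, and the next lemma goes back to Nakajima \cite{Nak01}. We include a proof which covers all graphs. It uses Mukai's Chern class argument for connectedness, as in \cite[\S4]{KLS06}.

\begin{lemma}\label{lem:irreducible}
For $x\in D(\lambda)$, the variety $X(\lambda,x)$ is smooth and irreducible of dimension $\delta(x,x)$.
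\end{lemma}

\begin{proof}
The pairs $(A,\phi)$ form the middle term of $C(M,M)$, the differential of the equation \eqref{eq:relation} is $\partial_1$, and the first term is the Lie algebra of $\GL(M)$. So by Lemma~\ref{lem:complex}, the variety $X(\lambda,x)$ is smooth of pure dimension $\delta(x,x)$.

Let $X_0$ be a connected component, and fix any point $M'\in X(\lambda,x)$. As $M$ varies in $X_0$, Lemma~\ref{lem:complex} shows that the middle cohomology of $C(M,M')$ forms a vector bundle $\mathcal{H}_{M'}$ of rank $\dim X_0$. Its class in the Grothendieck group is $\sum_ku_k(\lambda,x)[\mathcal{M}_k^*]$. Hence the degree of its top Chern class does not depend on $M'$.

The element $(\phi,0)\in\ker\partial_1$ defines a section of $\mathcal{H}_{M'}$. This section vanishes at $M$ if and only if there is a graded map $g\colon M\to M'$ with $\phi'g=\phi$ and $A'_hg=gA_h$ for all $h$. The kernel of such a map is a submodule inside $\ker\phi$, so $g$ is an isomorphism. Thus, if $M'\in X_0$, the section has exactly one zero and the top Chern class has positive degree. If $M'\notin X_0$, the section has no zeros and the degree is zero. The second case is therefore impossible, and $X_0=X(\lambda,x)$.
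\end{proof}

\begin{lemma}\label{lem:sort}
Let $\lambda=\lambda^1+\dots+\lambda^n$ be a sum of dominant weights and let $x\in D(\lambda)$. Among the decompositions $x=x^1+\dots+x^n$ with $x^a\in D(\lambda^a)$, there is exactly one with $\delta(x^a,x^b)=0$ for all $a<b$. If $(y^1,\dots,y^n)$ is any other decomposition, then
\[
x^1+\dots+x^a\le y^1+\dots+y^a\quad\text{for all }a.
\]
\end{lemma}

\begin{proof}
Write $W=W^1\oplus\dots\oplus W^n$ according to the decomposition of $\lambda$. For a $\lambda$-module $M$, let $F^aM$ be the largest submodule which $\phi$ maps into $W^1\oplus\dots\oplus W^a$. Then $F^0M=0$ and $F^nM=M$. The quotient $F^aM/F^{a-1}M$, with the $W^a$-component of $\phi$, is stable by the maximality of $F^{a-1}M$. So the dimension vectors of these quotients form a decomposition of $x$, which we call the \emph{type} of $M$.

The space $F^aM$ is the common kernel of all the maps $\phi A_{h_1}\cdots A_{h_m}$, $m\geq0$, taken modulo $W^1\oplus\dots\oplus W^a$. Hence the dimension of each of its graded pieces is upper semicontinuous on $X(\lambda,x)$. In particular, the modules of a given type $T$ form a locally closed subset $X_T$. We claim that for every decomposition $T=(x^1,\dots,x^n)$ the set $X_T$ is nonempty, and
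\begin{equation}\label{eq:stratum}
\dim X_T=\sum_{a\geq b}\delta(x^a,x^b).
\end{equation}

Write $M=M^1\oplus\dots\oplus M^n$, where $M^a$ has dimension vector $x^a$. Call a map from $M$ to $M$ or to $W$ \emph{triangular} if it sends the $a$th summand into the sum of the first $a$ summands, for all $a$. Let $U$ be the variety of triangular pairs $(A,\phi)$ which satisfy \eqref{eq:relation} and whose diagonal blocks are stable. It contains the direct sums of $\lambda^a$-modules, so it is nonempty.

Take a point of $U$ and a nonzero submodule $N$. Let $b$ be minimal with $N\subset M^1\oplus\dots\oplus M^b$. The projection of $N$ is a nonzero submodule of the diagonal block $M^b$, so $\phi(N)$ has a nonzero $W^b$-component. It follows that $M$ is stable and that $F^aM=M^1\oplus\dots\oplus M^a$. Conversely, every module of type $T$ becomes a point of $U$ once we split its filtration, and isomorphisms preserve the filtration. Thus $U$ maps onto $X_T$, and the fibres are free orbits of the triangular subgroup of $\GL(M)$.

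At a point of $U$, the triangular maps form a subcomplex of $C(M,M)$. This subcomplex has a filtration whose associated graded is $\bigoplus_{a\geq b}C(M^a,M^b)$. By Lemma~\ref{lem:complex}, the map $\partial_1$ of the subcomplex is surjective. So $U$ is smooth, and its dimension is that of the middle term of the subcomplex minus that of the last term. The first term is the Lie algebra of the triangular subgroup. This proves \eqref{eq:stratum}.

By linearity, $\delta(x,x)=\sum_{a,b}\delta(x^a,x^b)$. Hence $X_T$ has codimension $\sum_{a<b}\delta(x^a,x^b)$, and each term of this sum is nonnegative by Lemma~\ref{lem:complex}. The finitely many sets $X_T$ partition $X(\lambda,x)$, which is irreducible by Lemma~\ref{lem:irreducible}. So exactly one of them has codimension zero, and it is dense. The inequalities follow from semicontinuity.
\end{proof}

\noindent{\bf 3.2. Symmetrizable Cartan matrices.}
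We now allow arbitrary $d_i$, and unfold the Cartan matrix as in \cite[\S14.1]{Lus93}. Take disjoint sets $O_1,\dots,O_r$ with $|O_i|=d_i$, and let $\theta$ permute each of them cyclically. For $i<j$, choose one $\theta$-orbit in $O_i\times O_j$, and join each pair in it by $-d_ic_{ij}/\mathrm{lcm}(d_i,d_j)$ edges. We obtain a graph with an automorphism $\theta$. Each vertex of $O_i$ has $-c_{ij}$ edges to $O_j$ for $j\ne i$, and none to $O_i$. Number the vertices so that $O_1$ comes first, then $O_2$, and so on. We mark the objects of \S3.1 for this graph with a hat.

The periodic word of the graph is a sequence of blocks, and the $k$th block lists the vertices of $O_{i_k}$. For $x\in\ZZ^\infty$, let $\hat x$ be equal to $x_k$ at every position of the $k$th block. Similarly, let $\hat\lambda$ be equal to $\lambda_i$ on $O_i$. If the position $l$ lies in the $k$th block, then the positions $hl$ lie in the blocks $k'$ with $k-r<k'<k$, and exactly $-c_{i_ki_{k'}}$ arrows $h$ lead to block $k'$. Therefore
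\begin{equation}\label{eq:fold}
\hat u_l(\hat\lambda,\hat x)=u_k(\lambda,x)\qquad\text{and}\qquad\hat\delta(\hat x,\hat y)=\delta(x,y).
\end{equation}
We define $D(\lambda)=\{x:\hat x\in\hat D(\hat\lambda)\}$.

\begin{lemma}\label{lem:fold}
Lemmas~\ref{lem:boxes} and~\ref{lem:sort} hold for every symmetrizable Cartan matrix.
\end{lemma}

\begin{proof}
Parts (c) and (d) of Lemma~\ref{lem:boxes} are immediate from \eqref{eq:fold} and the definition. For (a) and (b), we add or remove a box at each position $l$ of the $k$th block in turn. This is allowed because $\hat u_l$ and $\hat u_{l+\hat r}$ involve no entry of that block other than the one at $l$.

The automorphism $\theta$ permutes the positions of each block cyclically, and $\theta(hl)=\theta(h)\theta(l)$. Hence it preserves $\hat\delta$ and each set $\hat D(\hat\lambda^a)$. It also fixes $\hat x$. By uniqueness, it fixes the decomposition of $\hat x$ given by Lemma~\ref{lem:sort}. This decomposition is therefore constant on blocks, so it has the form $(\hat x^1,\dots,\hat x^n)$ with $x^a\in D(\lambda^a)$. By \eqref{eq:fold}, the decomposition $(x^1,\dots,x^n)$ has the required vanishing. Every decomposition of $x$ gives one of $\hat x$, so uniqueness and the inequalities follow too.
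\end{proof}

\begin{lemma}\label{lem:equal}
We have $\Bc(\lambda)=Z(\lambda)=D(\lambda)$. Moreover, if $x\in\ZZ^\infty$ and $mx\in Z(m\lambda)$ for some integer $m\geq1$, then $x\in Z(\lambda)$.
\end{lemma}

\begin{proof}
If $\tilde f_ix=x+e_k$, then $\sigma_k>\sigma_{k-r}$, so $u_k(\lambda,x)>0$ by \eqref{eq:sigma}. Hence $\Bc(\lambda)\subset Z(\lambda)$. By Lemma~\ref{lem:boxes}(a), we have $Z(\lambda)\subset D(\lambda)$. It remains to show that $mx\in D(m\lambda)$ implies $x\in\Bc(\lambda)$. Such an $x$ is nonnegative, and we use induction on $|x|$.

Suppose that $x\neq0$. Let $l$ be the last position with $x_l>0$, and put $i=i_l$. Then $\sigma_l>0$ and $\sigma_k=0$ for $k>l$, so $K_i$ is finite. By Lemma~\ref{lem:boxes}(c) and linearity, $u_i(\lambda,x)\geq0$, which means that $\sigma_i\geq\sigma_{i-r}$. So $k=\max K_i$ is positive and $\tilde e_ix=x-e_k$. By the choice of $k$ we have $u_{k+r}(\lambda,x)\le-1$, and hence $u_{k+r}(m\lambda,mx)\le-m$. Subtracting $e_k$ raises $u_{k+r}$ by one. So Lemma~\ref{lem:boxes}(b) applies $m$ times and gives $m(x-e_k)\in D(m\lambda)$. By induction $\tilde e_ix\in\Bc(\lambda)$, and so $x=\tilde f_i\tilde e_ix\in\Bc(\lambda)$.
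\end{proof}

Lemmas~\ref{lem:boxes}(d), \ref{lem:sort}, \ref{lem:fold} and~\ref{lem:equal} together give the sorting theorem.

\begin{theorem}\label{thm:sort}
For all dominant weights $\lambda^1,\dots,\lambda^n$, we have
\[
Z(\lambda^1+\dots+\lambda^n)=Z(\lambda^1)+\dots+Z(\lambda^n).
\]
Each element of this set is the content of exactly one sorted tableau $(x^1,\dots,x^n)$ of shape $(\lambda^1,\dots,\lambda^n)$. Among all tableaux of this shape and content, the sorted one minimizes every coordinate of every partial sum $x^1+\dots+x^a$.
\end{theorem}

\noindent{\bf 3.3. Quadratic relations.}
We return to the group $G$. By Theorem~\ref{thm:basis} and Lemma~\ref{lem:equal}, the set $Z(\lambda)$ has $\dim V(\lambda)$ elements, so $S$ has finitely many variables. A monomial of $S$ is \emph{sorted} if it can be written as $P_{a_1,x^1}\cdots P_{a_n,x^n}$, where $a_1\le\dots\le a_n$ and $(x^1,\dots,x^n)$ is a sorted tableau. By Theorem~\ref{thm:sort}, every monomial has the same image under \eqref{eq:monomial} as exactly one sorted monomial. The next result is an analogue, in all types, of the sorting Gr\"obner bases of \cite[Chapter~14]{Stu96}.

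\begin{theorem}\label{thm:quad}
The ideal $J$ has a quadratic Gr\"obner basis. It consists of the binomials
\[
P_{a,x}P_{b,y}-P_{a,x'}P_{b,y'},
\]
where the first monomial is not sorted, the second one is sorted, and $x+y=x'+y'$.
\end{theorem}

\begin{proof}
Choose an integer $C$ which exceeds $|x|$ for every variable $P_{a,x}$, and define the \emph{rank} of $P_{a,x}$ to be $Ca+|x|$. Let $(x,y)$ be a sorted tableau of shape $(\mu^a,\mu^a)$. Comparing it with $(y,x)$ in Theorem~\ref{thm:sort} gives $x\le y$, so either $|x|<|y|$ or $x=y$. Thus the factors of a sorted monomial, in their sorted order, have weakly increasing ranks, and factors of equal rank are equal. It follows that we may test whether a monomial is sorted by listing its factors in any order of weakly increasing rank. For tableaux, being sorted is a condition on pairs of columns. Hence a monomial is sorted if and only if all its quadratic divisors are sorted.

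We order monomials first by degree. In a fixed degree, the larger monomial is the one whose factors have the \emph{smaller} sum of squared ranks. Remaining ties are broken by any monomial order. Let $P_{a,x}P_{b,y}$ be unsorted, with its factors in order of weakly increasing rank. Let $(x',y')$ be the sorted tableau with the same shape and content as $(x,y)$. By Theorem~\ref{thm:sort}, we have $x'\le x$ and $x'\neq x$. So sorting moves the two ranks apart and preserves their sum, which increases the sum of their squares. Hence $P_{a,x}P_{b,y}$ is the initial term of its binomial.

We have shown that every unsorted monomial is divisible by the initial term of one of the binomials. The sorted monomials are linearly independent modulo $J$, so the binomials form a Gr\"obner basis.
\end{proof}

\section{Coxeter tableau algebras}\label{sec:algebras}

In this section we identify $S/J$ with an initial algebra of $\Ac$. By Lemma~\ref{lem:equal}, the basis of $R_{\mu^a}$ in Theorem~\ref{thm:basis} is indexed by $Z(\mu^a)$. We denote its elements by $p_{a,x}$. The Pl\"ucker ideal $I$ is the kernel of the map $S\to\Ac$ which sends $P_{a,x}$ to $p_{a,x}$.

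Choose $L$ so that the finitely many columns of shapes $\omega_1,\dots,\omega_r$ are supported in $[L]$. By Theorem~\ref{thm:sort}, all columns are then supported in $[L]$. Consider the homomorphism
\begin{equation}\label{eq:embedding}
\Ac\longrightarrow\KK[z_1,\dots,z_q,t_1,\dots,t_L],\qquad f\longmapsto z^m f(\gamma(t_1,\dots,t_L))\quad\text{for $f$ of degree $m$}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $G$ be any simply connected semisimple group over $\KK$, with any numbering of its simple roots, and let $\mu^1,\dots,\mu^q$ be any nonzero dominant weights.
\begin{itemize}
\item[(a)] The map \eqref{eq:embedding} is injective, and the Pl\"ucker forms are a SAGBI basis of $\Ac$.
\item[(b)] There is a weight vector $\wb$ with $\init_\wb(I)=J$.
\item[(c)] The toric ideal $J$ has a quadratic Gr\"obner basis. The ring $S/J$ is normal, Cohen-Macaulay and Koszul.
\end{itemize}
\end{theorem}

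\begin{proof}
(a) By Theorem~\ref{thm:basis} and Lemma~\ref{lem:equal}, the map \eqref{eq:embedding} sends a basis of $\Ac$ to polynomials with the distinct initial terms
\begin{equation}\label{eq:semigroup}
z^mt^x,\qquad m\in\mathbb{N}^q,\quad x\in Z(m\cdot\mu).
\end{equation}
So the map is injective, and these are all the initial monomials of elements of $\Ac$. By Theorem~\ref{thm:sort}, they are exactly the products of the initial terms $z_at^x$ of the Pl\"ucker forms. Hence the Pl\"ucker forms are a SAGBI basis. In particular they generate $\Ac$, and $S/I$ and $S/J$ have the same $\mathbb{N}^q$-graded Hilbert function.

(b) Give each $z_a$ weight zero and give $t_k$ weight $\nu_k$, where $\nu_1\gg\dots\gg\nu_L>0$. Since there are finitely many Pl\"ucker forms, we may assume that $z_at^x$ is the only term of largest weight of $p_{a,x}$. Let $\wb$ give $P_{a,x}$ the weight $\sum_k\nu_kx_k$. Take a nonzero $F\in I$, and let $e$ be the largest weight of its terms. Substitute the polynomials $p_{a,x}$ into $F$. The result is zero, and its part of weight $e$ is the image of $\init_\wb(F)$ under \eqref{eq:monomial}. Hence $\init_\wb(I)\subset J$. Both ideals have the Hilbert function of $I$, so they are equal.

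(c) The Gr\"obner basis is given in Theorem~\ref{thm:quad}, and it implies that $S/J$ is Koszul. By Lemma~\ref{lem:equal}, the exponents in \eqref{eq:semigroup} form a saturated subsemigroup of $\ZZ^{q+L}$. So $S/J$ is normal, and it is Cohen-Macaulay by Hochster's theorem.
\end{proof}

Let $\Delta(\lambda)\subset\mathbb{R}^L$ be the convex hull of $Z(\lambda)$.

\begin{corollary}\label{cor:polytopes}
For all dominant weights $\lambda$ and $\mu$, we have $\Delta(\lambda+\mu)=\Delta(\lambda)+\Delta(\mu)$, and the same identity holds for the sets of lattice points. The lattice polytope $\Delta(\lambda)$ has exactly $\dim V(\lambda)$ lattice points. It is the Nakashima-Zelevinsky polytope of the periodic word, that is, the closed convex hull of $\bigcup_{m\geq1}\frac1m\Bc(m\lambda)$.
\end{corollary}

\begin{proof}
A lattice point $x$ of $\Delta(\lambda)$ is a rational convex combination of columns. So $mx$ is a sum of $m$ columns of shape $\lambda$ for some $m\geq1$, and $x\in Z(\lambda)$ by Lemma~\ref{lem:equal}. Hence $Z(\lambda)$ is the set of lattice points of $\Delta(\lambda)$. All the statements now follow from Theorem~\ref{thm:sort} and the equality $Z(\lambda)=\Bc(\lambda)$.
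\end{proof}

The argument for reflexivity below follows \cite{Ste19}, where the integrality of the polytope is a hypothesis.

\begin{corollary}\label{cor:fano}
Every flag variety $G/Q$ has a Gr\"obner degeneration, in its Pl\"ucker embedding, to a normal Gorenstein toric Fano variety.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} and Corollary~\ref{cor:polytopes}, the special fibre is the normal toric variety of the polytope $\Delta(\mu^1+\dots+\mu^q)$. Let $\kappa$ be the weight of the anticanonical bundle of $G/Q$. The weights $\kappa$ and $\mu^1+\dots+\mu^q$ are positive combinations of the same fundamental weights. So their polytopes have the same normal fan, and it suffices to show that $\Delta(\kappa)$ is reflexive.

The Ehrhart polynomial of $\Delta(\kappa)$ is $E(m)=\dim V(m\kappa)=\chi(G/Q,\Lc_{m\kappa})$. Serre duality gives $E(-m)=(-1)^{\dim G/Q}E(m-1)$. By Ehrhart reciprocity, $m\Delta(\kappa)$ has $E(m-1)$ lattice points in its relative interior for all $m\geq1$. By Hibi's criterion \cite{Hib92}, a lattice polytope with this property is a translate of a reflexive polytope.
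\end{proof}

We finish with Schubert varieties. Let $\Pi=\{k_1<\dots<k_n\}$ be a set of positive integers such that $k\in\Pi$ and $k>r$ imply $k-r\in\Pi$. Suppose that the expression $w=s_{i_{k_n}}\cdots s_{i_{k_1}}$ is reduced, and let $X_w\subset G/B$ be the Schubert variety of $w$. The elements obtained in this way are the inverses of the sortable elements of Reading \cite{Rea07} for the Coxeter element $s_1\cdots s_r$.

\begin{corollary}\label{cor:schubert}
Let $G$ be as above, or let $G$ be a symmetrizable Kac-Moody group over $\CC$. Then Theorem~\ref{thm:main} holds for the algebra $\bigoplus_mH^0(X_w,\Lc_{m\cdot\mu})$, if we keep only the columns supported in $\Pi$ and put $t_k=0$ for $k\notin\Pi$.
\end{corollary}

\begin{proof}
Let $Z_\Pi(\lambda)$ be the set of columns of shape $\lambda$ supported in $\Pi$, and take $L\geq k_n$. When $t_k=0$ for $k\notin\Pi$, the point $\gamma(t_1,\dots,t_L)B$ lies in $X_w$. For $x\in Z_\Pi(\lambda)$, this substitution does not change the initial term $t^x$ of $p_x$. So these $p_x$ restrict to linearly independent sections on $X_w$.

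By \cite{Kas93b} and the Demazure character formula (see \cite[II.14]{Jan03} and \cite[Chapter~8]{Kum02}), the dimension of $H^0(X_w,\Lc_\lambda)$ is the number of vectors of the form
\[
\tilde f_{i_{k_n}}^{\,m_n}\cdots\tilde f_{i_{k_1}}^{\,m_1}\,0,\qquad m_1,\dots,m_n\geq0.
\]
We claim that these vectors lie in $Z_\Pi(\lambda)$. Suppose that $k\in\Pi$ and that $x\geq 0$ is supported in $\Pi\cap[k]$. Then $\sigma_k\geq0$ and $\sigma_l=0$ for $l>k$. So $\tilde f_{i_k}$, if defined, adds a box at one of the positive positions $k,k-r,k-2r,\dots$, all of which lie in $\Pi\cap[k]$. The claim follows by induction.

Hence the $p_x$ with $x\in Z_\Pi(\lambda)$ restrict to a basis of $H^0(X_w,\Lc_\lambda)$. Since columns are nonnegative, the content of a tableau is supported in $\Pi$ if and only if all its columns are. So Theorem~\ref{thm:sort} and the last statement of Lemma~\ref{lem:equal} hold for the finite sets $Z_\Pi(\lambda)$. The proofs of Theorems~\ref{thm:quad} and~\ref{thm:main} use nothing else.
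\end{proof}

\begin{remark}
In an infinite irreducible Weyl group, all powers of a Coxeter element are reduced \cite{Spe09}. So we may take $\Pi=[mr]$ for any $m$ in Corollary~\ref{cor:schubert}, and the corresponding Schubert varieties exhaust the Kac-Moody flag variety.
\end{remark}

\begin{remark}
In the language of \cite{BLMM}, Theorem~\ref{thm:main} says that the tropicalization of every flag variety, in the Pl\"ucker coordinates given by the dual canonical basis, has a maximal prime cone. By Example~\ref{ex:A}, for $\mathrm{SL}_n$ with the usual numbering it is the Gelfand-Cetlin cone. In general the sorted monomials in the Pl\"ucker forms are a basis of $\Ac$. Expanding each unsorted product of two forms in this basis gives straightening relations, whose $\wb$-initial forms are the binomials of Theorem~\ref{thm:quad}.
\end{remark}

\end{document}
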